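\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ms}{\mathsf}
\newcommand{\tiG}{\tilde{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\def\End{\operatorname{End}}
\def\Hom{\operatorname{Hom}}
\def\GL{\operatorname{GL}}
\def\SO{\operatorname{SO}}
\def\ind{\operatorname{ind}}
\def\tr{\operatorname{tr}}

\title{Semisimple characters and unicity of types for $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a symplectic, special orthogonal or unitary group over a non-archimedean local field whose residue field has odd order greater than three. We classify the irreducible representations of a special maximal compact subgroup $K$ which occur in only one Bernstein block of $G$: they are exactly the ones which contain a semisimple type. There is no restriction on the block, on the depth or on the ramification. We deduce that a cuspidal representation has a type on $K$ only if it is compactly induced from $K$, and that this type is unique for symplectic and unramified unitary groups. Further we prove that any compact open subgroup of $G$ has only finitely many typical representations for a given block.
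\end{abstract}

\section{Introduction}

An irreducible representation $\tau$ of a compact open subgroup of a $p$-adic group $G$ is called \emph{typical} if all irreducible representations of $G$ which contain $\tau$ lie in one Bernstein block. The types of Bushnell and Kutzko~\cite{BK98} are examples, and so is every constituent of the representation induced from a type to a maximal compact subgroup $K$. The problem of \emph{unicity of types} asks if $K$ has other typical representations. It comes from the inertial Langlands correspondence, which is formulated with typical representations of $K$.

Henniart~\cite{He} solved the problem for $\GL_2$, and Pa\v{s}k\=unas~\cite{Pa} for the cuspidal blocks of $\GL_N$. In depth zero there are results of Nadimpalli~\cite{Na} for $\GL_N$, of Latham~\cite{La} for cuspidal blocks, and of Mondal and Nadimpalli~\cite{MN} for hyperspecial subgroups of split classical groups. Latham and Nevins treated many tame toral cuspidal representations~\cite{LN1}, and they reduced the general tame cuspidal case to open questions on buildings and finite groups~\cite{LN2}. For classical groups in odd residue characteristic, Stevens~\cite{St05,St08} and Miyauchi and Stevens~\cite{MS} constructed types for all blocks from self-dual semisimple characters. The intertwining and conjugacy theorems of~\cite{SkSt,KSS}, and those of Skodlerack~\cite{Sk2} for quaternionic forms, compare two objects which both come from this construction. Unicity asks for such a theorem when one of the two is an arbitrary representation of $K$. We prove it here for all blocks, wild and non-cuspidal ones included, when $K$ is special.

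Let $F|F_0$ be an extension of degree at most two of non-archimedean local fields of odd residue characteristic $p$, and let $(V,h)$ be a non-degenerate $\epsilon$-hermitian space over $F$. Let $G$ be its unitary, symplectic or special orthogonal group; we leave out the split torus $\SO(1,1)$. Throughout we assume that
\[\text{the residue field $k_F$ of $F$ has more than three elements.}\]
This is automatic for unramified unitary groups. For a lattice $L$ put $L^\#=\{v\mid h(v,L)\subseteq\mf p_F\}$. Every compact subgroup of $G$ lies in the stabilizer $K$ of a lattice $L$ with
\begin{equation}\label{eqL}
\mf p_FL\subseteq L^\#\subseteq L.
\end{equation}
We call $K$ \emph{special} if the form induced by $h$ on $L/L^\#$ is anisotropic. Up to rescaling $h$, this includes all special maximal compact subgroups of Bruhat and Tits, in particular the hyperspecial ones.

A self-dual semisimple character comes with a lattice function $\Lambda$, an element $\beta$ of the Lie algebra with centralizer $G_\beta$, compact open subgroups $J^1\subseteq J$, and an extension $\kappa$ to $J$ of a Heisenberg representation of $J^1$. Roughly, it is in \emph{standard position} if $\Lambda$ is a special vertex for $G_\beta$ next to $L$, with stabilizer $K\cap G_\beta$; see Definition~\ref{defTypes}.

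\begin{theorem}[see~\ref{thmMain}]
Let $K$ be special. For an irreducible representation $\tau$ of $K$ the following are equivalent:
\begin{itemize}
\item $\tau$ is typical.
\item $\tau\cong\ind_J^K(\kappa\otimes\rho)$ for a self-dual semisimple character in standard position and an irreducible representation $\rho$ of the finite reductive group $J/J^1$.
\item $\tau$ contains a semisimple type defined on a subgroup of $K$.
\end{itemize}
\end{theorem}

We obtain the following further results:
\begin{itemize}
\item If $K$ is special and $\tau$ is typical for a cuspidal representation $\pi$, then $\pi\cong\ind_K^G\tau$. For symplectic and unramified unitary groups $\pi$ determines $\tau$, see Corollary~\ref{corCusp}.
\item Any compact open subgroup of $G$ has only finitely many typical representations for a given block, see Theorem~\ref{thmFinite}.
\end{itemize}
We do not obtain a classification for non-special $K$, and we do not treat $k_F=\mathbb F_3$ or the quaternionic forms.

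The proof starts from a semisimple character which intertwines with $\tau$, and it moves $\Lambda$ towards $L$. Two ideas come from earlier work. Perturbing the character by a character which is trivial on $K$ goes back to~\cite{Pa}, see also~\cite{LN2}. Passing to a neighbouring facet is used in~\cite{La,LN2}. Our main tool is the graded lattice of $L$ with respect to $\Lambda$. In Section~\ref{secGraded} we show that it is stable under the positive part of the graded ring of $F[\beta]$. For special $K$ this produces a direction in which $\Lambda$ comes closer to $L$. The sign in Alvis--Curtis duality shows that the move is allowed, see Sections~\ref{secInv} and~\ref{secAdapted}. What remains is a question on finite classical groups, which we answer in Section~\ref{secClass} with the help of Glauberman's character formula.

\section{Self-dual semisimple characters}

\subsection{Fixing notation}

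All representations are smooth and complex, and $\ind$ is compact induction. Two representations of compact open subgroups \emph{meet} if they have a common constituent on the intersection of the two groups. They \emph{intertwine} if one meets a conjugate of the other.

We put $A=\End_F(V)$ and $\tiG=A^\times$. We write $*$ for the adjoint anti-involution of $h$, and $\sigma(g)=(g^*)^{-1}$. An element $x$ is \emph{skew} if $x^*=-x$. We fix a Galois invariant character $\psi_F$ of $F$ which is trivial on $\mf p_F$ and not on $o_F$, and we put $\psi_A=\psi_F\circ\tr$ and $\psi_a(1+x)=\psi_A(ax)$. Note that $\psi_A(x^*)=\psi_A(x)$.

A \emph{lattice function} is a decreasing left-continuous family $(\Lambda(r))_{r\in\mathbb R}$ of lattices in $V$ with $\Lambda(r+1)=\mf p_F\Lambda(r)$ and with rational jumps. We put $\Lambda(r+)=\bigcup_{r'>r}\Lambda(r')$, and we call $\Lambda$ \emph{self-dual} if $\Lambda(r)^\#=\Lambda((-r)+)$ for all $r$. Let $\mf a_r=\mf a_r(\Lambda)$ be the induced filtration of $A$, let $P(\Lambda)=G\cap\mf a_0^\times$ and let $P_+(\Lambda)=G\cap(1+\mf a_{0+})$. Multiplying all indices by a common denominator gives a lattice sequence as in~\cite{St05}. We call this \emph{integral indexing}.

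\subsection{First definitions}

A \emph{datum} is a triple $\Delta=(\Lambda,\beta,\theta)$, where $[\Lambda,n,0,\beta]$ is a self-dual semisimple stratum for some $n$, possibly null, and $\theta$ is a $\sigma$-fixed semisimple character of the subgroup $H^1=H^1(\beta,\Lambda)$ of $\tiG$. We refer to~\cite{St05,MS} for the definitions. The element $\beta$ is skew, and $E=F[\beta]$ is a product of fields $E_i$, $i\in I$. The idempotents $1^i$ are permuted by $*$, and this permutation of $I$ is also denoted by $\sigma$. We have $V=\bigoplus V^i$, and $\Lambda$ is an \emph{$o_E$-lattice function}: $\Lambda=\bigoplus\Lambda^i$ and $\mf p_{E_i}\Lambda^i(r)=\Lambda^i(r+1/e_i)$, where $e_i=e(E_i|F)$.

Let $P_\beta$ and $P_{\beta,+}$ be the intersections of $P(\Lambda)$ and $P_+(\Lambda)$ with $G_\beta$. The datum defines open subgroups $H^1\cap G\subseteq J^1\subseteq P_+(\Lambda)$ and $J=P_\beta J^1$, with
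\[\ms G:=J/J^1=P_\beta/P_{\beta,+}.\]
There is a unique irreducible representation $\eta$ of $J^1$ containing $\theta|_{H^1\cap G}$, and it restricts to a multiple of this character. The group $\ms G$ is a finite reductive group. We write $\ms G^\circ$ for its identity component and $J^\circ$, $P_\beta^\circ$ for the preimages. Then $P^\circ_\beta$ is a parahoric subgroup of $G_\beta$.

For every other self-dual $o_E$-lattice function $\Lambda'$ there is the \emph{transfer} $\Delta'=(\Lambda',\beta,\theta')$; its objects carry a prime. Transfer is transitive, and for $g\in G_\beta$ the transfer to $g\Lambda$ is the $g$-conjugate. The \emph{family} of $\Delta$ is the set of all $G$-conjugates of its transfers.

\begin{theorem}[{\cite[8.5]{Dat}, \cite[\S\S3--4]{St08}, \cite{MS}}]\label{thmEta}\
\begin{enumerate}[(i)]
\item Every irreducible representation of $G$ contains $\eta$ for some datum.
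\item The space $\Hom_{J^1\cap{}^gJ^1}(\eta,{}^g\eta)$ has dimension one for $g\in J^1G_\beta J^1$, and it is zero for the other $g\in G$.
\item $\eta$ extends to $J$. Let $\kappa$ be an extension and let $\Delta'$ be a transfer with $\mf a_0(\Lambda')\subseteq\mf a_0(\Lambda)$. Then $\eta'$ has an extension $\kappa'$ to $J'$ such that $\kappa'$ and $\kappa|_{P'_\beta J^1}$ induce isomorphic representations of $P'_\beta P_+(\Lambda')$.
\end{enumerate}
\end{theorem}

We also need the defining sequence of $\theta$. The next statement uses integral indexing, and we put $H^t=H^1\cap(1+\mf a_t)$.

\begin{theorem}[{\cite[\S3]{St05}, \cite[3.3.9]{BK93}, \cite[\S9]{SkSt}, \cite{MS}}]\label{thmDefSeq}
There are skew elements $\gamma_t\in\beta+\mf a_{-t}$, $t\geq0$, with $\gamma_0=\beta$, such that $F[\gamma_t]$ is a product of fields and $\Lambda$ is an $o_{F[\gamma_t]}$-lattice sequence, and such that the following holds. Put $\gamma=\gamma_t$, let $B$ be its centralizer in $A$ and let $\mf b_j=B\cap\mf a_j$.
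\begin{enumerate}[(i)]
\item If $x\in\mf a_j$ and $[\gamma,x]\in\mf a_{j-t}$, then $x\in\mf b_j+\mf a_{j+1}$.
\item For $t\geq1$ the group $H^t$ contains $1+\mf b_t$, and the character $\theta_0=\theta\psi_{\gamma-\beta}$ of $H^t$ agrees on $1+\mf b_t$ with a character of $B^\times$.
\item For $t\geq1$ the $\tiG$-intertwining of $\theta|_{H^{t+1}}$ is $SB^\times S$, for a subgroup $S$ of $1+\mf a_1$ which normalizes $H^t$. All $S$-conjugates of $\theta_0$ agree on $1+\mf b_t$.
\end{enumerate}
\end{theorem}

Assertion (i) is usually stated for $j=0$. The general case follows from that one applied to $\gamma\oplus\gamma$ and the sum of $\Lambda$ and a translate. The last sentence of (iii) comes from the formula $\theta_0^u=\theta_0\psi_{u^{-1}\gamma u-\gamma}$.

\subsection{Graded objects and moves}\label{subsecMoves}

Put $\mc V_r=\Lambda(r)/\Lambda(r+)$ and $\mc V=\bigoplus_r\mc V_r$. The form $h$ induces perfect pairings $\mc V_r\times\mc V_{-r}\to k_F$. The graded ring $\bigoplus_r\mf a_r/\mf a_{r+}$ acts on $\mc V$ and inherits $*$. It contains the graded ring $\mc E=\prod_i\mc E^i$ of $E$. Here $\mc E^i$ is a Laurent polynomial ring over $k_{E_i}$ in a variable of degree $1/e_i$, so $\mc E_0=\prod_ik_{E_i}$.

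The group $\ms G$ acts faithfully on $\mc V$ by graded $\mc E$-linear isometries, and $\ms G^\circ$ is a direct product of general linear, unitary, symplectic and special orthogonal groups of $k_{E_i}$-spaces $\mc V^i_r$. As $|k_F|>3$, the action of a maximally split torus on the root groups shows:
\begin{equation}\label{eqQU}
\text{the unipotent radical of a parabolic subgroup $\ms Q$ has no non-trivial $\ms Q$-invariant character.}
\end{equation}
The same holds in the Levi subgroups of $\ms G^\circ$.

We choose an extension $\kappa$ of $\eta$ to $J$. For a representation $\Pi$ of $G$ we obtain a representation $R_\Delta(\Pi)=\Hom_{J^1}(\kappa,\Pi)$ of $\ms G$. It contains $\rho$ if and only if $\Pi$ contains $\kappa\otimes\rho$. In the situation of Theorem~\ref{thmEta}(iii) the image of $P'^\circ_\beta$ in $\ms G^\circ$ is a parabolic subgroup $\ms Q$, and the image of $P'_{\beta,+}$ is its unipotent radical $\ms U$. Restriction and Frobenius reciprocity give
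\begin{equation}\label{eqInd}
\ind_{J'^1}^{P_+(\Lambda')}\eta'\cong\ind_{P'_{\beta,+}J^1}^{P_+(\Lambda')}\kappa,\qquad R_{\Delta'}(\Pi)\cong R_\Delta(\Pi)^{\ms U}.
\end{equation}
The second isomorphism is $\ms G'$-equivariant. As an isomorphism of vector spaces it holds for every representation $\Pi$ of $P_+(\Lambda')$.

Let $\mc X$ be a totally isotropic graded $\mc E$-submodule of $\mc V$ and let $\varepsilon>0$ be small and rational. We split every jump $r$ of $\Lambda$ into $r-\varepsilon$, $r$ and $r+\varepsilon$ by putting
\[\Lambda'(r-\varepsilon)=\Lambda(r),\qquad \Lambda'(r)/\Lambda(r+)=(\mc X_{-r})^\perp,\qquad \Lambda'(r+\varepsilon)/\Lambda(r+)=\mc X_r.\]
This defines a self-dual $o_E$-lattice function with $\mf a_0(\Lambda')\subseteq\mf a_0(\Lambda)$, which we call the \emph{move of $\Lambda$ along $\mc X$}. Its parabolic subgroup $\ms Q$ is the stabilizer of $\mc X$ in $\ms G^\circ$. Every parabolic subgroup arises from a succession of moves.

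\subsection{Types}

\begin{definition}\label{defTypes}
A \emph{semisimple type} is a pair $(J,\kappa\otimes\rho)$, where $\rho$ is an irreducible representation of $\ms G$ with cuspidal restriction to $\ms G^\circ$, and where no orthogonal factor of $\ms G^\circ$ is the group of a hyperbolic plane.

Let $K$ be the stabilizer of a lattice $L$ as in~\eqref{eqL}. A datum is in \emph{standard position} if
\begin{itemize}
\item $\Lambda(0+)\subseteq L\subseteq\Lambda(0)$ and $P_\beta=K\cap G_\beta$, so that $J\subseteq K$,
\item $\mc V_0$ has no non-zero totally isotropic $\mc E_0$-submodule, and
\item the jumps of $\Lambda^i$ lie in $\frac1{2e_i}\ZZ$, for all $i\in I$.
\end{itemize}
\end{definition}

The following consequences of the theory of covers are only used in the implication (iii)$\Rightarrow$(i) of Theorem~\ref{thmMain} and in Corollary~\ref{corCusp}.

\begin{theorem}[{\cite{MS}, see also \cite[\S1.2 and 6.13]{HKSS}}]\label{thmCovers}
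A semisimple type is typical. If an irreducible cuspidal representation of $G$ contains $\eta$, then $G_\beta$ has compact centre and $P_\beta^\circ$ is a maximal parahoric subgroup.
\end{theorem}

\section{Invariants under intertwining}\label{secInv}

We fix a datum and $\kappa$. The \emph{cuspidal rank} of an irreducible representation of $\ms G^\circ$ is the relative semisimple rank of the Levi subgroup in its cuspidal support.

\begin{proposition}\label{propInv}
Let $(J^\bullet,P^\bullet)$ be $(J,P_\beta)$ or $(J^\circ,P^\circ_\beta)$. Let $\rho$ and $\rho'$ be irreducible representations of $J^\bullet/J^1$ such that $\lambda=\kappa\otimes\rho$ and $\lambda'=\kappa\otimes\rho'$ intertwine in $G$. Then $\lambda$ meets ${}^g\lambda'$ for some $g\in G_\beta$. For any such $g$ put $\Gamma=P^\bullet\cap{}^gP^\bullet$.
\begin{enumerate}[(i)]
\item Let $z\in\Gamma$ have finite order prime to $p$, and suppose that $\rho(z)$ and $\rho'(g^{-1}zg)$ are scalars. Then $\tr\lambda(z)$ and $\tr\lambda'(g^{-1}zg)$ are non-zero and have the same argument.
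\item Let $J^\bullet=J^\circ$. Then $\rho$ and $\rho'$ have the same cuspidal rank. If they are cuspidal, then the two maps $\Gamma\to\ms G^\circ$ induced by $x\mapsto x$ and $x\mapsto g^{-1}xg$ are surjective and have the same kernel.
\end{enumerate}
\end{proposition}

\begin{proof}
The existence of $g$ follows from Theorem~\ref{thmEta}(ii). Put $N=J^1\cap{}^gJ^1$. The group $\Gamma$ acts on the line $\Hom_N(\kappa,{}^g\kappa)$ by a character $\chi$. The space $\Hom_N(\lambda,{}^g\lambda')$ is the tensor product of this line with $\Hom_{\mathbb C}(\rho,{}^g\rho')$. Thus
\begin{equation}\label{eqChi}
\Hom_\Gamma(\rho,\chi\otimes{}^g\rho')\neq0.
\end{equation}

(i) By Glauberman's formula~\cite[13.6]{Is} there are a root of unity $\zeta_1$ and an irreducible character $\eta_1$ of the centralizer $C_{J^1}(z)$ such that $\tr\kappa(zx)=\zeta_1\eta_1(x)$ for all $x\in C_{J^1}(z)$. In the same way ${}^g\kappa$ gives $\zeta_2$ and $\eta_2$. The number $\chi(z)$ is the mean of $\overline{\tr\kappa}\cdot\tr{}^g\kappa$ over $zN$. The order of $z$ is prime to $p$, so the map $(u,x)\mapsto uzxu^{-1}$ from $N\times C_N(z)$ to $zN$ is, on finite quotients, surjective with fibres of equal size. We can therefore take the mean over $zC_N(z)$, and we get
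\[\chi(z)=\zeta_1^{-1}\zeta_2\,\langle\eta_2,\eta_1\rangle_{C_N(z)}.\]
The last factor is a non-negative integer and $|\chi(z)|=1$, so $\chi(z)=\zeta_1^{-1}\zeta_2$. Now~\eqref{eqChi} says that the scalars $\zeta_1\rho(z)$ and $\zeta_2\rho'(g^{-1}zg)$ are equal. The two traces are positive multiples of them.

(ii) Call the two maps $\mathrm{pr}_1$ and $\mathrm{pr}_2$. As for any two parahoric subgroups, see~\cite{Mo}, their images are parabolic subgroups $\ms Q_1$ and $\ms Q_2$, with unipotent radicals $\ms U_1=\mathrm{pr}_1(\ker\mathrm{pr}_2)$ and $\ms U_2=\mathrm{pr}_2(\ker\mathrm{pr}_1)$, and they identify the reductive groups $\ms Q_1/\ms U_1$ and $\ms Q_2/\ms U_2$. The character $\chi$ is trivial on $\ker\mathrm{pr}_1\cap\ker\mathrm{pr}_2\subseteq N$. By~\eqref{eqQU} it is trivial on both kernels, and then on the unipotent elements of $\ms Q_1/\ms U_1$. By~\eqref{eqChi} the representations $\rho^{\ms U_1}$ and $\chi\otimes\rho'^{\,\ms U_2}$ have a common constituent. So the cuspidal ranks agree, and in the cuspidal case $\ms U_1=\ms U_2=1$.
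\end{proof}

Let $i=\sigma(i)$ be an index such that $*$ is trivial on $k=k_{E_i}$. A \emph{torus factor} for $i$ is a factor of $\ms G^\circ$ which belongs to $i$ and has the form $\GL_1(k)$ or $\SO_2(k)$, split or not. We extend its characters to $\ms G^\circ$ trivially on the other factors.

\begin{corollary}\label{corTwist}
Let $\ms T_1$ be a torus factor for $i$ and let $\rho$ be an irreducible cuspidal representation of $\ms G^\circ$. There are at most two characters $\xi$ of $\ms T_1$ such that $\kappa\otimes\rho\xi$ intertwines with $\lambda=\kappa\otimes\rho$.
\end{corollary}

\begin{proof}
For $j\in I$ let $\bar V^j$ be the semisimple representation $\bigoplus_{0\leq r<1/e_j}\mc V^j_r$ of $\ms G^\circ$, with scalars extended to an algebraic closure of $k_{E_j}$. The non-trivial one-dimensional constituents of $\bar V^i$ form pairs $\nu_{\ms T}^{\pm1}$, one for each torus factor $\ms T$. The character $\nu_{\ms T}$ is faithful on $\ms T$, and $\ms T$ is the common kernel of all the other constituents of all the $\bar V^j$.

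Define a function $f_{\ms T}$ on $\nu_{\ms T}(\ms T)$ by sending $\nu_{\ms T}(t)$ to $\tr\lambda(z)/|\tr\lambda(z)|$, where $z\in P_\beta^\circ$ is a lift of $t$ of order prime to $p$. This is well defined, since such lifts are conjugate. Let $\Sigma(\lambda)$ be the multiset of the functions $f_{\ms T}$, each taken up to inverting the variable.

Suppose that $\lambda'=\kappa\otimes\rho\xi$ intertwines with $\lambda$. By Proposition~\ref{propInv}(ii) we obtain an automorphism $w=\mathrm{pr}_2\mathrm{pr}_1^{-1}$ of $\ms G^\circ$. The group $\Gamma$ stabilizes the two $o_{E_j}$-lattices $\Lambda^j(0)$ and $g\Lambda^j(0)$, so $\bar V^j\circ w\cong\bar V^j$ by the Brauer--Nesbitt theorem. Hence $w$ permutes the torus factors, and $\nu_{w\ms T}\circ w=\nu_{\ms T}^{\pm1}$. The lifts can be chosen in $\Gamma$, so Proposition~\ref{propInv}(i) gives $\Sigma(\lambda)=\Sigma(\lambda')$. The twist multiplies $f_{\ms T_1}$ by $\xi$ and does not change the other functions. Thus $f_{\ms T_1}\xi$ is $f_{\ms T_1}$ or its composite with the inversion.
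\end{proof}

The cuspidal rank will be used through the next lemma.

\begin{lemma}\label{lemSign}
Let $\ms Q$ be a parabolic subgroup of $\ms G^\circ$ with unipotent radical $\ms U$, and let $M\neq0$ be a finite dimensional representation of a subgroup $\ms H$ of $\ms Q$. Suppose that all constituents of $\ind_{\ms H}^{\ms G^\circ}M$ have the same cuspidal rank. Then $\ms U$ lies in $\ms H$ and acts trivially on $M$.
\end{lemma}

\begin{proof}
Let $\mathbf u$ be the characteristic function of the set of unipotent elements. Alvis--Curtis duality is an isometry which sends $\mathbf u$ to a positive multiple of the regular character. It sends an irreducible character $\rho$ of cuspidal rank $l$ to $(-1)^l$ times an irreducible character; see~\cite[Chapters 8 and 9]{DM}. Thus $(-1)^l\langle\rho,\mathbf u\rangle>0$.

Let $M'$ be the $\ms Q$-stable complement of the $\ms U$-fixed vectors in $\ind_{\ms H}^{\ms Q}M$. The function $\mathbf u|_{\ms Q}$ is inflated from $\ms Q/\ms U$. Therefore
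\[\langle\ind_{\ms Q}^{\ms G^\circ}M',\mathbf u\rangle=\langle M',\mathbf u|_{\ms Q}\rangle=0.\]
All constituents contribute to the left side with the same sign, so $M'=0$. Hence $\ms U$ acts trivially on $\ind_{\ms H}^{\ms Q}M$, which is the assertion.
\end{proof}

\section{Data adapted to a typical representation}\label{secAdapted}

From now on $K$ is the stabilizer of a lattice $L$ as in~\eqref{eqL}, not necessarily special. Unless stated otherwise, $\tau$ is an irreducible representation of $K$ which is typical for a block $\mf s$, and $\Pi=\ind_K^G\tau$. By Mackey's formula an irreducible representation of a compact open subgroup which meets $\tau$ occurs in $\Pi$.

\begin{lemma}\label{lemTrans}
Any two irreducible representations of compact open subgroups which occur in $\Pi$ intertwine. There is a family $\mc F$, depending only on $\mf s$, which contains a datum whose $\eta$ meets $\tau$.
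\end{lemma}

\begin{proof}
A non-zero Bernstein component of $\Pi$ is finitely generated, so it has an irreducible quotient, and this quotient contains $\tau$. Thus $\Pi$ lies in $\mf s$. The irreducible objects of $\mf s$ are the subquotients of the representations parabolically induced from the unramified twists of one cuspidal representation of a Levi subgroup. These induced representations have isomorphic restrictions to any compact open subgroup. One of them, say $\pi_{\mf s}$, is irreducible, by generic irreducibility~\cite[VI.8.5]{Re}. So every irreducible representation of a compact open subgroup which occurs in $\Pi$ occurs in $\pi_{\mf s}$, and the first assertion follows. For $\mc F$ we take the family of a datum whose $\eta$ occurs in $\pi_{\mf s}$.
\end{proof}

We call a datum \emph{adapted} if it lies in $\mc F$ and its $\eta$ meets $\tau$. For an adapted datum let $\ms K$ be the image of $K\cap J$ in $\ms G$, and put
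\[\ms H=\ms K\cap\ms G^\circ,\qquad M=\Hom_{K\cap J^1}(\kappa,\tau).\]
Then $M$ is a non-zero representation of $\ms K$. The restriction of $\Pi$ to $J$ contains $\ind_{K\cap J}^J\tau$, and therefore
\begin{equation}\label{eqR}
\ind_{\ms K}^{\ms G}M\subseteq R_\Delta(\Pi),\qquad\ind_{\ms H}^{\ms G^\circ}M\subseteq R_\Delta(\Pi)|_{\ms G^\circ}.
\end{equation}
By Lemma~\ref{lemTrans} and Proposition~\ref{propInv}(ii), the pair $(\ms H,M)$ satisfies the hypothesis on cuspidal ranks in Lemma~\ref{lemSign}.

\begin{proposition}\label{propMove}
Let $\Delta$ be adapted and let $\Lambda'$ be a self-dual $o_E$-lattice function. There is an adapted datum with lattice function $\Lambda'$ in each of the following cases:
\begin{enumerate}[(i)]
\item $\Lambda'$ is the move of $\Lambda$ along a $\ms K$-stable $\mc X$.
\item $\mf a_0(\Lambda)\subseteq\mf a_0(\Lambda')$.
\end{enumerate}
\end{proposition}

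\begin{proof}
(i) The group $\ms H$ lies in the stabilizer $\ms Q$ of $\mc X$, so $\ms U$ acts trivially on $M$ by Lemma~\ref{lemSign}. Hence the restriction of $\kappa$ to $P'_{\beta,+}J^1$ meets $\tau$, and so does the representation of $P_+(\Lambda')$ induced from it. By~\eqref{eqInd} and Mackey's formula a $P_+(\Lambda')$-conjugate of $\eta'$ meets $\tau$.

(ii) The representation $\ind_{J^1}^{P_+(\Lambda)}\eta$ meets $\tau$. By~\eqref{eqInd}, with the roles exchanged, it is induced from an extension of $\eta'$. Thus a $P_+(\Lambda)$-conjugate of $\eta'$ meets $\tau$, and $P_+(\Lambda)$ fixes $\Lambda'$.
\end{proof}

\section{The graded lattice}\label{secGraded}

We fix an adapted datum. Let $\mc N_r$ and $\mc N^\#_r$ be the images of $L\cap\Lambda(r)$ and $L^\#\cap\Lambda(r)$ in $\mc V_r$. Lattice duality gives $\mc N^\#_r=(\mc N_{-r})^\perp$. The graded space $\mc N=\bigoplus\mc N_r$ is stable under $\ms K$ and under the non-negative part of the graded ring of $F$. We want to prove:

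\begin{proposition}\label{propStable}\
\begin{enumerate}[(i)]
\item $\mc N$ is stable under all idempotents $1^i$. It is stable under $k_{E_i}$ if $\sigma(i)\neq i$, or if $*$ is non-trivial on $k_{E_i}$.
\item $\mc N$ is stable under $\mc E_r$ for all $r>0$.
\end{enumerate}
\end{proposition}

\subsection{Degree zero}

\begin{proof}[Proof of Proposition~\ref{propStable}(i)]
Let $z\in E^\times\cap G$ have finite order prime to $p$. It is central in $G_\beta$. By Lemma~\ref{lemTrans} and Proposition~\ref{propInv}(i) it acts by the same scalar on all constituents of $\ind_{\ms K}^{\ms G}M$. So its image lies in $\ms K$, and $z$ preserves $\mc N$.

Let $\sigma(i)=i$ and let $*$ be non-trivial on $E_i$. We take for $z$ a root of unity of norm one in $E_i$, and $1$ on the other blocks. The choice $-1$ shows that $1^i$ preserves $\mc N$. If $*$ is non-trivial on $k_{E_i}$, then the elements of norm one generate the ring $k_{E_i}$.

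Let $\sigma(i)\neq i$, and identify the two residue fields with $k=k_{E_i}$ via $*$. We take $z=(\zeta,\zeta^{-1})$ on these two blocks and $1$ elsewhere. The choice $\zeta=-1$ gives $1^i+1^{\sigma(i)}$. The subring of $k\times k$ generated by the pairs $(\zeta,\zeta^{-1})$ is either $k\times k$ or the graph of an automorphism. The latter is impossible, because $|k|>4$.

At most one index remains, with $E_i=F=F_0$, and its idempotent is $1$ minus the sum of the others.
\end{proof}

\subsection{Positive degree}

In this subsection we use integral indexing. Let $\mc B^{(t)}$ be the graded ring of the centralizer of $\gamma_t$ and let $\mc E^{(t)}$ be the graded ring of $F[\gamma_t]$. A splitting basis shows that $\mc B^{(t)}=\End_{\mc E^{(t)}}(\mc V)$, so the centre of $\mc B^{(t)}$ is $\mc E^{(t)}$.

Fix $t\geq1$, and let $\gamma$, $B$ and $\mf b_j$ be as in Theorem~\ref{thmDefSeq}. We define $\psi_B$ in the same way as $\psi_A$, from characters of level one of the field factors of $F[\gamma]$. The tame corestriction $s:A\to B$ is given by $\psi_A(xb)=\psi_B(s(x)b)$ for $b\in B$. It is a map of $B$-bimodules. By duality $s(\mf a_j)=\mf b_j$ and $\ker s=[\gamma,A]$. Let $\delta_t\in\mc B^{(t)}_{-t}$ be the class of $s(\beta-\gamma)$.

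\begin{lemma}\label{lemChain}
$\mc B^{(t-1)}$ is the centralizer of $\delta_t$ in $\mc B^{(t)}$, and $\mc E^{(t-1)}=\mc E^{(t)}[\delta_t]$.
\end{lemma}

\begin{proof}
Put $d=\gamma_{t-1}-\gamma\in\mf a_{-t}$, so that $s(d)$ represents $\delta_t$. Suppose that $x\in\mf a_j$ commutes with $\gamma_{t-1}$. Then $[\gamma,x]=-[d,x]\in\mf a_{j-t}$, so $x\in x_0+\mf a_{j+1}$ for some $x_0\in\mf b_j$. Modulo $\mf b_{j-t+1}$ we get
\[[s(d),x_0]=s([d,x_0])\equiv s([d,x])=0.\]

Conversely suppose that $x_0\in\mf b_j$ and $[s(d),x_0]\in\mf b_{j-t+1}$. Then $[d,x_0]+[\gamma,x_1]\in\mf a_{j-t+1}$ for some $x_1\in A$. In particular $[\gamma,x_1]\in\mf a_{j-t}$. By repeated use of Theorem~\ref{thmDefSeq}(i) we can change $x_1$ by an element of $B$ such that $x_1\in\mf a_{j+1}$. Then $[\gamma_{t-1},x_0+x_1]\in\mf a_{j-t+1}$. By Theorem~\ref{thmDefSeq}(i) for $t-1$, the class of $x_0$ lies in $\mc B^{(t-1)}$.

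The second assertion is the double centralizer theorem for one endomorphism, applied over the fraction field of each factor of $\mc E^{(t)}$. It descends, because a graded $\mc E^{(t)}$-submodule of $\mc B^{(t)}$ is a direct summand.
\end{proof}

\begin{lemma}\label{lemSkew}
Every skew element of degree $t$ in $\mc E^{(t-1)}$ preserves $\mc N$.
\end{lemma}

\begin{proof}
Take $v\in L\cap\Lambda(j)$ and an $F$-linear form $\ell$ on $V$ which maps $L+\Lambda(j+t+1)$ into $\mf p_F$. Let $a_0$ be the endomorphism $x\mapsto\ell(x)v$, and put $a=a_0-a_0^*$. We have $\psi_A(a_0x)=\psi_F(\ell(xv))$ for $x\in A$. This is $1$ if $x\in\mf a_{t+1}$ or if $xL\subseteq L$. So $a\in\mf a_{-t}$, and $\psi_a$ is a $\sigma$-fixed character of $1+\mf a_t$. It is trivial on $K\cap(1+\mf a_t)$, because $u-1$ and $(u-1)^*$ preserve $L$ for $u\in K$.

\emph{Step 1: the derived strata intertwine.} The restrictions of $\theta$ and $\theta\psi_a$ to $H^t\cap G$ both meet $\tau$. By Lemma~\ref{lemTrans} some $g\in G$ intertwines them. As $p$ is odd, a $\sigma$-fixed character of a $\sigma$-stable pro-$p$-group is determined by its restriction to the fixed points. So $g$ intertwines $\theta$ and $\theta\psi_a$ on $H^t$. These characters agree on $H^{t+1}$, hence $g\in SbS$ for some $b\in B^\times$.

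The group $S$ fixes $\psi_{\beta-\gamma}$ and $\psi_a$ on $1+\mf a_t$. By Theorem~\ref{thmDefSeq}(ii) and (iii), the element $b$ intertwines $\psi_{\beta-\gamma}$ and $\psi_{\beta-\gamma+a}$ on $1+\mf b_t$. By duality the cosets $s(\beta-\gamma)+\mf b_{1-t}$ and $s(\beta-\gamma+a)+\mf b_{1-t}$ contain $B^\times$-conjugate elements. Let $\alpha\in\mc B^{(t)}_{-t}$ be the class of $s(a)$. Taking leading terms in the characteristic polynomials of these elements, we obtain
\begin{equation}\label{eqCharPol}
\det(X-\delta_t-\alpha)=\det(X-\delta_t)
\end{equation}
over each factor of $\mc E^{(t)}$.

\emph{Step 2: we differentiate.} Let $E'$ be a field factor of $F[\gamma]$. On the corresponding summand of $V$ we have $\psi_F\circ\ell=\psi_{E'}\circ\ell'$ for an $E'$-linear form $\ell'$. There $s(a_0)$ is $x\mapsto\ell'(x)v'$, where $v'$ is the component of $v$. So $s(a_0)$ has rank at most one over $E'$. The same holds for $s(a_0^*)$, because $a_0^*$ has rank at most one over $F$. Hence $\alpha$ has rank at most two over each factor, and $\det(X-\delta_t-y\alpha)$ has degree at most two in $y$.

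Replacing $\ell$ by its $o_{F_0}$-multiples in~\eqref{eqCharPol}, we see that this polynomial is constant on $y\in k_{F_0}$. This field has at least three elements, so the linear term vanishes, that is $\tr((X-\delta_t)^{-1}\alpha)=0$. We expand in $X^{-1}$ and obtain $\tr(\delta_t^m\alpha)=0$ for all $m\geq0$. By Lemma~\ref{lemChain} we have $\tr(z\alpha)=0$, over each factor, for all $z\in\mc E^{(t-1)}$.

Now let $z$ be skew of degree $t$, with a skew lift $\dot z\in\mf b_t$. We get
\[1=\psi_B(s(a)\dot z)=\psi_A(a\dot z)=\psi_F(2\ell(\dot zv)).\]
This holds for all $\ell$ as above, so $\dot zv\in L+\Lambda(j+t+1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propStable}(ii)]
Fix $i\in I$ and let $t$ be the smallest positive degree in $\mc E^i$. It is enough to show that $\mc E^i_t$ preserves $\mc N$. By Lemma~\ref{lemChain} we have $\mc E=\mc E^{(t-1)}[\delta_1,\ldots,\delta_{t-1}]$. For $0<m<t$ the element $1^i\delta_m$ lies in $\mc E^i_{-m}=0$. Thus multiplication by $1^i$ maps one factor $\mc E'$ of $\mc E^{(t-1)}$ isomorphically onto $\mc E^i$ and kills the others. We apply Lemma~\ref{lemSkew} and part (i) in four cases.
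\begin{itemize}
\item If $*$ does not preserve $\mc E'$, every element of $\mc E^i_t$ has the form $1^i(z-z^*)$ with $z\in\mc E'_t$.
\item If $*$ is the identity on $\mc E'$, the skew element $\gamma_{t-1}$ vanishes on this factor. So $\mc E^i$ is the graded ring of $F$.
\item If $*$ is non-trivial on $\mc E'$ but trivial on $\mc E'_0$, all elements of $\mc E'_t$ are skew.
\item If $*$ is non-trivial on $\mc E'_0$, then $\mc E'_t$ contains a non-zero skew element. Further, either $\sigma(i)\neq i$ or $*$ is non-trivial on $k_{E_i}$, so $k_{E_i}$ preserves $\mc N$.
\end{itemize}
In each case $\mc E^i_t$ preserves $\mc N$.
\end{proof}

\section{Classification of typical representations}\label{secClass}

\subsection{Closest data}

Let $c(\Lambda)$ be the smallest $c\geq0$ such that $L\subseteq\Lambda(-c)$. By duality we have
\[\Lambda(c+)\subseteq L^\#\subseteq L\subseteq\Lambda(-c),\qquad c=c(\Lambda).\]

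\begin{lemma}\label{lemMin}
There is a positive integer $N$, depending only on $\dim V$, such that $c(\Lambda)$ attains its minimum over all adapted data at a datum with jumps in $\frac1N\ZZ$.
\end{lemma}

\begin{proof}
Let $\Delta$ be adapted. Let $(\Lambda_m)_{m\in\ZZ}$ be the strictly decreasing chain of its lattices, and let $r_m$ be the jump from $\Lambda_m$ to $\Lambda_{m+1}$. The jumps satisfy the conditions
\[r_m\leq r_{m+1},\qquad r_{m^*}=-r_m,\qquad r_{m'}=r_m+1/e_i.\]
Here $m^*$ is defined by $\Lambda_m^\#=\Lambda_{m^*+1}$. The last condition is imposed whenever the $i$th block jumps at $m$ and at $m'$, and $\mf p_{E_i}\Lambda^i_m=\Lambda^i_{m'}$. Conversely every rational solution defines a self-dual $o_E$-lattice function $\Lambda'$, by $\Lambda'(r)=\Lambda_m$ for the least $m$ with $r_m\geq r$. By Proposition~\ref{propMove}(ii) it belongs to an adapted datum.

The conditions force periodicity, so they define a bounded polytope in at most $\dim V$ variables. Let $\Lambda_{m_0}$ be the smallest member of the chain which contains $L$. We minimize a further variable $c$ subject to $c\geq0$ and $c\geq-r_{m_0}$. This linear programme has integer coefficients of absolute value at most two, and its constants lie in $\frac1{(\dim V)!}\ZZ$. By Cramer's rule an optimal vertex has coordinates in $\frac1N\ZZ$, where $N$ depends only on $\dim V$.

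So every adapted datum can be replaced, without increasing $c(\Lambda)$, by one with jumps in $\frac1N\ZZ$. For these data $c(\Lambda)$ lies in $\frac1N\ZZ_{\geq0}$.
\end{proof}

\begin{proposition}\label{propClose}
The minimum of $c(\Lambda)$ over the adapted data is at most $\frac12$. It is zero if $K$ is special.
\end{proposition}

\begin{proof}
Take a datum at which the minimum $c$ is attained, and suppose that the assertion fails. We claim that
\begin{equation}\label{eqIso}
\mc E_{2c}\,\mc N_{-c}\subseteq\mc N^\#_c=(\mc N_{-c})^\perp.
\end{equation}
If $c>\frac12$, then $\mc E_{2c}=\varpi_F\mc E_{2c-1}$ for a uniformizer $\varpi_F$, and the claim follows from Proposition~\ref{propStable}(ii) and $\varpi_FL\subseteq L^\#$. Now let $K$ be special and $c>0$. A vector $v\in L\cap\Lambda(c)$ satisfies $h(v,v)\in\mf p_F$, so it lies in $L^\#$, because $L/L^\#$ is anisotropic. Thus $\mc N_c=\mc N_c^\#$, and the claim follows again from Proposition~\ref{propStable}(ii).

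By~\eqref{eqIso} the graded module $\mc X=\mc E\mc N_{-c}$ is totally isotropic, and it is $\ms K$-stable. The move $\Lambda'$ along $\mc X$ satisfies $L\subseteq\Lambda'(-c+\varepsilon)$. By Proposition~\ref{propMove}(i) this contradicts the minimality of $c$.
\end{proof}

\begin{theorem}\label{thmFinite}
A compact open subgroup of $G$ has only finitely many isomorphism classes of irreducible representations which are typical for a given block.
\end{theorem}

\begin{proof}
The constituents of a representation induced from a typical one are typical. So it is enough to consider the groups $K$. For a fixed $\beta$, the self-dual $o_E$-lattice functions with jumps in $\frac1N\ZZ$ form finitely many $G_\beta$-orbits. For each of them only finitely many lattices lie between $\Lambda(\frac12+)$ and $\Lambda(-\frac12)$. Hence the data in $\mc F$ with jumps in $\frac1N\ZZ$ and $c(\Lambda)\leq\frac12$ form finitely many $K$-conjugacy classes. By Lemma~\ref{lemMin} and Proposition~\ref{propClose}, the representation $\tau$ occurs in $\ind_{K\cap J^1}^K\eta$ for one of them.
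\end{proof}

\subsection{The residual space}

From now on $K$ is special. Among the adapted data with $c(\Lambda)=0$ we choose one for which $\dim\mc V_0$ is minimal. Then $J^1\subseteq P_+(\Lambda)\subseteq K$. We put
\[Y=L^\#/\Lambda(0+)\subseteq\mc V_0,\qquad\text{so that}\qquad Y^\perp=L/\Lambda(0+).\]
The $k_F$-space $Y$ is totally isotropic, every isotropic vector of $Y^\perp$ lies in $Y$, and $\ms K$ is the stabilizer of $Y$. The operators in Proposition~\ref{propStable}(i) preserve $Y$, since their adjoints preserve $Y^\perp=\mc N_0$. In particular $Y=\bigoplus Y^i$. However $Y^i$ need not be a $k_{E_i}$-space, and we still have to show that $P_\beta$ lies in $K$.

\begin{proposition}\label{propResidual}
$Y$ contains no non-zero $\mc E_0$-submodule. If $Y^i\neq0$, then $\sigma(i)=i$, the involution $*$ is trivial on $k_{E_i}$, and $\mc V_0^i$ has dimension one over $k_{E_i}$.
\end{proposition}

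\begin{proof}
Let $X$ be the largest $\mc E_0$-submodule of $Y$. Then $\mc EX$ is totally isotropic and $\ms K$-stable. The move along $\mc EX$ has $c=0$, and its residual space is $X^\perp/X$. So $X=0$ by Proposition~\ref{propMove}(i) and minimality.

Let $Y^i\neq0$ and put $k=k_{E_i}$ and $W=\mc V_0^i$. The space $Y^i$ contains no $k$-line. Thus $k\neq k_F$, and by Proposition~\ref{propStable}(i) we have $\sigma(i)=i$ and $*$ is trivial on $k$. The form on $W$ is the trace of a symmetric or alternating $k$-bilinear form $\langle\ ,\ \rangle$. Let $\ms G_W$ be its special orthogonal or symplectic group, which is a direct factor of $\ms G^\circ$. The stabilizer $\ms H_W$ of $Y^i$ in $\ms G_W$ is a direct factor of $\ms H$. We assume $\dim_kW\geq2$ and derive a contradiction.

\emph{Step 1: $W$ is a semisimple $k_F[\ms H_W]$-module.} For $\ms G_W=\SO_2$ the order of the group is prime to $p$. In the other cases suppose that the image of $k_F[\ms H_W]$ in $\End_k(W)$ has a radical $\mf r\neq0$, and let $\mf r^m$ be its last non-zero power. The radical is stable under $*$. So $Z=\mf r^mW$ is a non-zero totally isotropic $k$-subspace, and it is $\ms H$-stable. By Lemma~\ref{lemSign} the group $\ms H$ contains the unipotent radical of the stabilizer of $Z$.

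Take $0\neq v\in Z$. In the alternating case put $n(x)=\langle x,v\rangle v$. In the symmetric case, where $\dim_k W\geq3$, take $w\in Z^\perp\setminus kv$ and put $n(x)=\langle x,v\rangle w-\langle x,w\rangle v$. For $y\in k$ the element $u=1+yn+\frac12y^2n^2$ lies in that unipotent radical, and $yn=\frac12(u-u^{-1})$. Thus $k\cdot n(Y^i)\subseteq Y^i$, which forces $n(Y^i)=0$. As $n$ is skew, its image lies in $Y^\perp$. This image contains the isotropic line $kv$, so $kv\subseteq Y$, which is impossible.

\emph{Step 2: a semilinear operator.} By Step 1 there is an $\ms H_W$-equivariant $k_F$-linear projection of $W$ onto $Y^i$, and it is not $k$-linear. Every $k_F$-linear endomorphism of $W$ is uniquely a sum of $\phi$-semilinear ones, where $\phi$ runs through the Galois group of $k|k_F$. Hence there are $\phi\neq1$ and a non-zero $\phi$-semilinear map $\Phi:W\to W$ which commutes with $\ms H_W$.

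We claim that for $\ms G_W\neq\SO_2$ there is an isotropic vector $v$ with $\langle v,\Phi v\rangle\neq0$. Suppose not, and put $b(v,w)=\langle v,\Phi w\rangle$. If $b(v,v)=0$ on a $k$-subspace, then $b$ is skew-symmetric there. It is then both linear and $\phi$-semilinear in each variable, so it vanishes on the subspace. This is a contradiction in the alternating case.

In the symmetric case take a hyperbolic pair $v_+,v_-$ with orthogonal complement $W_0$, and an anisotropic $w\in W_0$. The vectors $v_++yw-\frac12y^2\langle w,w\rangle v_-$, $y\in k$, are isotropic. The nine functions $y^l\phi(y)^m$, $0\leq l,m\leq2$, are distinct monomials of degree less than $|k|$, so they are linearly independent. Therefore $b$ vanishes on the span of $v_+$, $v_-$ and $w$. In particular $b(w,w)=0$ for all $w\in W_0$, so $b$ vanishes on $W_0$. The anisotropic vectors span $W_0$, and we get $b=0$. This proves the claim.

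\emph{Step 3: too many twists.} Suppose first that $\ms G_W\neq\SO_2$. Take $v$ as in the claim, and let $\ms Q$ be the stabilizer of $kv$ in $\ms G^\circ$, with unipotent radical $\ms U$. An element of $\ms H\cap\ms U$ fixes the non-degenerate plane spanned by $v$ and $\Phi v$ pointwise, and it acts trivially on $v^\perp/kv$. So $\ms H\cap\ms U=1$. An element of $\ms H\cap\ms Q$ which acts on $v$ by $y$ acts on $\Phi v$ by $\phi(y)$, so $y\phi(y)=1=y\phi^{-1}(y)$. Hence the image of $\ms H\cap\ms Q$ in $\ms T=\GL(kv)$ has at most $\sqrt{|k|}+1$ elements.

If $\ms G_W=\SO_2$, we put $\ms T=\ms G_W$, $\ms Q=\ms G^\circ$ and $\ms U=1$. For a generator $u$ of the cyclic group $\ms H_W$ the scalar $u+u^{-1}$ commutes with $\Phi$, so it lies in the fixed field of $\phi$. Thus $\ms H_W$ has again at most $\sqrt{|k|}+1$ elements.

In both cases let $\Xi$ be the group of characters of $\ms T$ which are trivial on the image of $\ms H\cap\ms Q$. As $|k|\geq25$, we have
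\[|\Xi|\geq\frac{|k|-1}{\sqrt{|k|}+1}=\sqrt{|k|}-1\geq4.\]
By~\eqref{eqR} the space $R_\Delta(\Pi)^{\ms U}$ contains $\ind_{\ms H\cap\ms Q}^{\ms Q/\ms U}M$, which is non-zero and invariant under twisting by $\Xi$. We pass to the cuspidal support of one of its constituents, using moves and~\eqref{eqInd}. This gives a transfer $\Delta'$, for which $\ms T$ is a torus factor, and a cuspidal representation $\rho$ of $\ms G'^\circ$ such that $\kappa'\otimes\rho\xi$ occurs in $\Pi$ for all $\xi\in\Xi$. By Lemma~\ref{lemTrans} these representations intertwine. This contradicts Corollary~\ref{corTwist}.
\end{proof}

\subsection{Unicity of types}

\begin{theorem}\label{thmMain}
Let $K$ be special and let $\tau$ be any irreducible representation of $K$. The following assertions are equivalent:
\begin{enumerate}[(i)]
\item $\tau$ is typical.
\item $\tau\cong\ind_J^K(\kappa\otimes\rho)$ for a datum in standard position and an irreducible representation $\rho$ of $J/J^1$.
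\item $\tau$ contains a semisimple type $(J,\lambda)$ with $J\subseteq K$.
\end{enumerate}
If $\tau$ is typical for $\mf s$, the datum in (ii) can be taken in the family $\mc F$ of Lemma~\ref{lemTrans}.
\end{theorem}

\begin{proof}
(i)$\Rightarrow$(ii): We start from the datum of Proposition~\ref{propResidual}. That proposition has three consequences.
\begin{itemize}
\item $\mc V_0$ has no non-zero totally isotropic $\mc E_0$-submodule $X$. Indeed, if $Y^{\sigma(i)}=0$ then $X^i\subseteq Y^\perp$, so $X^i\subseteq Y$ and $X^i=0$. Otherwise $\mc V^i_0$ is a non-degenerate line.
\item Every $\mc E_0$-linear isometry of $\mc V_0$ preserves $Y$, because it acts by $\pm1$ on the blocks with $Y^i\neq0$.
\item $o_EL=\Lambda(0)$, because the orthogonal of $\mc E_0Y^\perp$ is an $\mc E_0$-submodule of $Y$.
\end{itemize}
By the last two points, $K\cap G_\beta$ is the stabilizer of $\Lambda(0)$ in $G_\beta$.

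For rational $y\in[0,1]$ we define $\Lambda_y$ by shifting every jump $r\in(0,1/e_i)$ of $\Lambda^i$ to $(1-y)r+y/(2e_i)$, and extending periodically. This is a self-dual $o_E$-lattice function with the same values as $\Lambda$ at $0$ and $0+$. So $P_+(\Lambda_y)\subseteq K$, and the transfer $\Delta_1$ to $\Lambda_1$ is in standard position.

The order $\mf a_0(\Lambda_y)$ is locally constant outside finitely many rational values of $y$, and at these values it contains the neighbouring orders. So we can go from $y=0$ to $y=1$ in finitely many steps with nested orders, and we apply~\eqref{eqInd} to $\tau$ at each step. The group $P_{\beta,+}$ is constant for $y<1$, so $\ms U$ is trivial in all steps but the last. Since $R_\Delta(\tau)\neq0$, we obtain $R_{\Delta_1}(\tau)^{\ms U}\neq0$.

Thus $\tau$ contains a representation $\kappa\otimes\rho$ for $\Delta_1$, with $\rho$ irreducible. Its intertwining in $K$ lies in
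\[K\cap J^1G_\beta J^1=J^1(K\cap G_\beta)J^1=J.\]
So $\ind_J^K(\kappa\otimes\rho)$ is irreducible and isomorphic to $\tau$.

(ii)$\Rightarrow$(iii): Among the data $\Delta'$ which arise from the given one by a succession of moves and satisfy $R_{\Delta'}(\tau)\neq0$, we choose one with a minimal order $\mf a_0(\Lambda')\cap\End_E(V)$. This makes sense: by the condition on $\mc V_0$ the moves do not change $\Lambda(0)$ and $\Lambda(0+)$, so $P'_\beta P_+(\Lambda')\subseteq K$. By minimality and~\eqref{eqInd}, the restriction of $R_{\Delta'}(\tau)$ to $\ms G'^\circ$ is cuspidal. No orthogonal factor belongs to a hyperbolic plane, because the move along an isotropic line of such a plane has $\ms U=1$ and makes the order smaller. So $\tau$ contains a semisimple type on $J'$.

(iii)$\Rightarrow$(i) follows from Theorem~\ref{thmCovers}.
\end{proof}

\begin{corollary}\label{corOneDatum}
Let $G$ be symplectic, or unitary with $F|F_0$ unramified, and let $K$ be special. Then all representations of $K$ which are typical for a given block have the form $\ind_J^K(\kappa\otimes\rho)$ with one and the same datum in standard position. For fixed $\kappa$ they determine $\rho$.
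\end{corollary}

\begin{proof}
In Proposition~\ref{propResidual} we have $Y=0$. Indeed, there is no symplectic line, and in the unitary case $*$ is non-trivial on $k_F$. So the datum constructed above satisfies $\Lambda(0)=L$, and $\Lambda$ is determined by $\Lambda(0)$ and $\beta$.

Take the data in $\mc F$ obtained from two typical representations. They are conjugates, by $g_1$ and $g_2$ say, of two transfers of one datum with element $\beta$. The $o_E$-lattices $g_1^{-1}L$ and $g_2^{-1}L$ are $G_\beta$-conjugate. On a pair of blocks exchanged by $\sigma$ this is clear. On a $\sigma$-fixed block the residual form is anisotropic, so it is the uniqueness of maximal lattices in a hermitian space. If $b\in G_\beta$ maps the first lattice to the second, then $g_2bg_1^{-1}$ lies in $K$ and conjugates the first datum to the second. The last assertion holds because the intertwining of $\eta$ in $K$ is $J$.
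\end{proof}

\begin{corollary}\label{corCusp}
Let $K$ be special and let $\pi$ be an irreducible cuspidal representation of $G$. An irreducible representation $\tau$ of $K$ is typical for the block of $\pi$ if and only if $\pi\cong\ind_K^G\tau$. In this case $\tau$ is induced from a cuspidal type of~\cite{St08,MS}, and it occurs in $\pi$ with multiplicity one. If $G$ is symplectic, or unitary with $F|F_0$ unramified, there is at most one such $\tau$.
\end{corollary}

\begin{proof}
If $\pi\cong\ind_K^G\tau$, then $\tau$ is typical and has multiplicity one, by Frobenius reciprocity. Conversely let $\tau$ be typical, and write it as in Theorem~\ref{thmMain}(ii). By Theorem~\ref{thmCovers} the group $G_\beta$ has compact centre, $P^\circ_\beta$ is maximal, and $\pi$ contains no transfer $\eta'$ with a smaller parahoric subgroup. By~\eqref{eqInd} the restriction of $\rho$ to $\ms G^\circ$ is cuspidal. So $(J,\kappa\otimes\rho)$ is a cuspidal type.

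Let $\rho'$ be a second irreducible representation of $\ms G$ with cuspidal restriction, and suppose that $g\in G_\beta$ intertwines $\kappa\otimes\rho$ with $\kappa\otimes\rho'$. By Proposition~\ref{propInv}(ii) the group $P_\beta^\circ\cap{}^gP^\circ_\beta$ maps onto $\ms G^\circ$. Thus the vertices $\Lambda$ and $g\Lambda$ of the building of $G_\beta$ coincide. So $g\in P_\beta$ and $\rho\cong\rho'$.

For $\rho'=\rho$ this shows that $\ind_K^G\tau$ has only scalar endomorphisms. It is a multiple of $\pi$, because the centre of $G$ is compact, so it is isomorphic to $\pi$. For general $\rho'$ it gives, with Corollary~\ref{corOneDatum}, the uniqueness of $\tau$.
\end{proof}

\end{document}
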